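\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\e}{\varepsilon}
\newcommand{\hd}{\dim_{\mathrm{hyp}}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Stable intersections and sums of Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two rational maps, neither of whose Julia sets is the whole sphere or lies in a circle. We prove that if their hyperbolic dimensions add up to more than $2$, then the Julia sets intersect stably for a dense set of the translations that make them meet. In particular, their arithmetic sum contains a disc. No perturbation of the maps is needed.
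\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns arithmetic sums of dynamically defined sets in the complex plane. Palis \cite{Pa} conjectured that the difference of two generic regular Cantor sets on the line either has measure zero or contains an interval. We prove the complex form of this statement for Julia sets, with no genericity assumption: once the dimensions add up to more than two, the difference contains a disc, and this disc survives small changes of the maps.

Let $R$ be a rational map of degree at least two, with Julia set $J(R)$. Its \emph{hyperbolic dimension} $\hd R$ is the supremum of the Hausdorff dimensions of the compact invariant sets on which $R$ is expanding. When $R$ is hyperbolic, it equals both the Hausdorff and the box dimension of $J(R)$. We omit $\infty$ when forming sums, and we count lines as circles.

Call $t\in\C$ a \emph{stable translation} for $(R_1,R_2)$ if
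$$J(\tilde R_1)\cap (\tilde t+J(\tilde R_2))\ne\emptyset$$
for all $(\tilde R_1,\tilde R_2,\tilde t)$ close to $(R_1,R_2,t)$, with the degrees fixed. The stable translations form an open subset of $\C$ contained in $J(R_1)-J(R_2)$.

On the line, Palis's conjecture was proved by Moreira and Yoccoz \cite{MY}. They showed that an open and dense set of pairs with dimension sum above one have stably intersecting translates. In the plane, Buzzard found stably intersecting Julia sets \cite{Bu1}, and used very thick Cantor sets to produce persistent homoclinic tangencies in $\C^2$ \cite{Bu2}. Biebler \cite{Bi} proved a thickness criterion. Avila, Lyubich and Zhang \cite{ALZ} have announced a mechanism for two classes of conformal systems, with an application to H\'enon maps.

The closest earlier result is that of Ara\'ujo, Moreira and Zamudio \cite{AMZ}, building on \cite{AM}. They obtain stable intersections for an open and dense set of pairs of conformal Cantor sets with dimension sum above two. Their proof perturbs the sets within the class of all conformal Cantor sets, so it does not decide the question for a given pair, or within a family of rational maps. For a given pair, Moreira and Zamudio \cite{MZ} computed the Hausdorff dimension of the sum under explicit hypotheses. For recent work on absolute continuity of convolutions on the line, see \cite{ARW}.

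Our main theorem is the following.

\begin{thm}\label{main}
Let $R_1,R_2$ be rational maps of degree at least two. Suppose that neither Julia set is the whole sphere or is contained in a circle. If
$$\hd R_1+\hd R_2>2,$$
then the stable translations are dense in $J(R_1)-J(R_2)$.
\end{thm}

Conjugating $R_2$ by $\zeta\mapsto-\zeta$ turns differences into sums. Since upper box dimension is subadditive under sums, the threshold $2$ is sharp:

\begin{cor}
Let $R_1,R_2$ be hyperbolic rational maps whose Julia sets $J_1,J_2$ are bounded and are not contained in circles.
\begin{enumerate}
\item If $\dim J_1+\dim J_2<2$, then $J_1+J_2$ has zero area.
\item If $\dim J_1+\dim J_2>2$, then $J_1+J_2$ is the closure of its interior.
\end{enumerate}
\end{cor}

For example, let $c$ lie outside the Mandelbrot set, so that the Julia set $J_c$ of $\zeta^2+c$ is a Cantor set. Then $J_c+J_c$ contains a disc for \emph{every} such $c$ with $\dim J_c>1$.

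We deduce Theorem \ref{main} from a result on holomorphic iterated function systems of the unit disc $\D$. The terms in it are defined in Section \ref{s:sys}.

\begin{thm}\label{ifs}
Let $K_1,K_2$ be the attractors of two Schwarzian separated, non-flat systems, with $\dim K_1+\dim K_2>2$. Let $g_1,g_2:\D\to\C$ be univalent. Then $g_1(K_1)$ and $t+g_2(K_2)$ intersect stably for a dense set of $t\in g_1(K_1)-g_2(K_2)$.
\end{thm}

\begin{remark}
We do not treat dimension sum exactly $2$, nor the case in which one Julia set lies in a circle.
\end{remark}

Here is an outline of the proof of Theorem \ref{ifs}. Put $\sigma=\dim K_1+\dim K_2-2$. For a fixed translation, the pairs of nearby pieces of size $2^{-n}$, one from each set, form a tree. The sets meet exactly when this tree is infinite. On average over translations, the tree has about $2^{\sigma n}$ vertices at depth $n$.

Suppose that no translation is stable. Then there are finite trees which grow for an arbitrarily long time at almost the largest possible exponential rate $\beta_*$. We rescale their vertices to unit size and give weight $2^{-\beta n}$ to depth $n$, as in Patterson's construction \cite{Pat}. For \emph{every} $\beta<\beta_*$, the limit is a locally finite measure on the space of relative positions of two pieces. It is invariant under subdivision, and homogeneous of degree $-\beta$ under dilation. We show that, for $\beta$ near $\beta_*$, one of its ergodic components is also invariant under translating one piece against the other. This determines $\beta$, and gives a contradiction.

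The additional invariance comes from polynomial divergence, as in Ratner's work \cite{Ra}, with averages supplied by a reverse martingale, as in \cite{BQ}. Take two nearby positions, pass to much larger pieces, and descend along a different branch. The two new positions differ by a translation, which is a cubic polynomial in the location of the branch.

In infinite measure, such an argument needs a window estimate: at the scale where the divergence appears, the mass must not all stay near the original branch. Following Mohammadi and Oh \cite{MO}, we prove a window estimate on a set of definite measure, and select the pair of points to fit it. In our setting both steps use entropy. The choice of $\beta$ near $\beta_*$ gives windows at most scales. Pairs exist at a positive proportion of scales because the Schwarzian derivative of the transition map records the branches already taken.

There are two obstructions. First, the Schwarzian derivatives coming from the two sets may cancel, as they do when a set is placed on top of itself. We give small weight to branches on which this happens often. Second, the translations obtained might all be parallel. We prevent this by passing to a subsystem which meets every cubic curve in a small set.

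\section{Holomorphic systems and their limit geometries}\label{s:sys}
Logarithms of real numbers and entropies are to base $2$.

\subsection{Limit geometries}
A \emph{system} is a finite family $\Phi=(f_i)_{i\in I}$ of at least two univalent maps $\D\to\D$, whose images have pairwise disjoint closures in $\D$. Fix a closed disc $D\subset\D$, centered at $0$, whose interior contains these closures. For a word $a=i_1\cdots i_n$, put $f_a=f_{i_1}\circ\cdots\circ f_{i_n}$ and $r_a=|f_a'(0)|$. A \emph{subsystem} is a system $(f_a)_{a\in W}$, where the words in $W$ have equal length.

Let $K$ be the attractor, $d$ its dimension, and $\mu$ the normalized $d$-dimensional Hausdorff measure on it. We use the Koebe distortion theorem and the following standard facts freely \cite{PU}. The measure $\mu$ is Ahlfors $d$-regular, and $\mu(f_aE)\asymp r_a^d\mu(E)$. A subsystem has dimension greater than $\alpha\in(0,2]$ once $\sum_{a\in W}r_a^\alpha$ exceeds a constant depending only on $\Phi$. It has dimension less than $d$ if $W$ omits a word of its length.

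Given two systems and univalent maps $g_1,g_2$, we say that $g_1(K_1)$ and $g_2(K_2)$ \emph{intersect stably} if they still meet after all small perturbations. Here the systems are perturbed uniformly on $\D$, and the $g_i$ uniformly on compact sets. Stable intersection for subsystems implies it for the full systems.

For univalent $g:\D\to\C$, write $[g]=(g-g(0))/g'(0)$. On compact sets $[g\circ f_a]=[f_a]+O(r_a)$, uniformly in $g$. Replacing $I$ by the set of all words of a large length, we assume that
\begin{equation}\label{contr}
|f_i'|\le\tfrac12\text{ on }D,\qquad |(g\circ f_i)'(0)|\le\tfrac13|g'(0)|\quad\text{for all univalent }g .
\end{equation}

Let $\Sigma$ be the compact space of left-infinite words. Put $k_a=[f_a]$. For $\theta\in\Sigma$, let $k_\theta$ be the limit of $k_a$ along the suffixes $a$ of $\theta$. These are the \emph{limit geometries} of Sullivan; see \cite{MY,AM}. They depend continuously on $\theta$, and $k_{\theta a}=[k_\theta\circ f_a]$. Their Schwarzian derivatives $S_\theta$ satisfy
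\begin{equation}\label{schw}
S_{\tilde\theta a}-S_{\theta a}=\big((S_{\tilde\theta}-S_\theta)\circ f_a\big)\,(f_a')^2 .
\end{equation}

\begin{definition}
The system is \emph{Schwarzian separated} if, for all $\theta\neq\tilde\theta$ in $\Sigma$, the Schwarzian derivative of $k_{\tilde\theta}\circ k_\theta^{-1}$ is non-constant. Equivalently, $(S_{\tilde\theta}-S_\theta)/(k_\theta')^2$ is non-constant. The system is \emph{flat} if some non-zero harmonic function on $\D$ vanishes on $K$.
\end{definition}

Schwarzian separation passes to subsystems. Related separation conditions appear in \cite{BKT,Ka}. For the rest of this section, $\Phi$ is Schwarzian separated and non-flat.

\subsection{Multipliers and slopes}
Let $\lambda_a$ be the derivative of $f_a$ at its fixed point.

\begin{lem}\label{mult}
The numbers $\lambda_a$ generate a dense subgroup of $\C^*$.
\end{lem}

\begin{proof}
Otherwise a non-trivial character $\varkappa(\zeta)=\exp(i\re(\alpha\ln\zeta))$ of $\C^*$ is trivial on all $\lambda_a$. By Liv\v sic's theorem \cite{Li,PP}, there is a continuous $b:K\to S^1$ with $\varkappa(f_i'(\xi))=b(f_i\xi)/b(\xi)$. Passing to the limit along suffixes gives
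$$\varkappa\big(k_\theta'(\xi)/k_\theta'(\xi_0)\big)=b(\xi_0)/b(\xi)\qquad(\xi,\xi_0\in K),$$
and the right side does not depend on $\theta$. So, for $\theta\ne\tilde\theta$, the non-constant harmonic function $\re(\alpha\ln(k_\theta'/k_{\tilde\theta}'))$ is constant on some $f_a(K)$. Composing with $f_a$ shows that $\Phi$ is flat.
\end{proof}

\begin{lem}\label{slopes}
Let $\Phi_1=\Phi$, let $\Phi_2$ be any system, and let $g_1,g_2$ be univalent. Given $s\in\C^*$ and left-infinite words $\theta_1,\theta_2$ in the two alphabets, there are words $a_n,b_n$, ending in longer and longer suffixes of $\theta_1,\theta_2$, with
$$(g_2\circ f_{b_n})'(0)\big/(g_1\circ f_{a_n})'(0)\to s .$$
\end{lem}

\begin{proof}
Denote one letter of each alphabet by $1$, and first take $\theta_i=\mathbf 1:=\cdots111$. The set $\mathcal S\subset\C^*$ of attainable $s$ is closed and non-empty. Let $\mathcal G$ be the closed semigroup $\{c\in\C^*:c\,\mathcal S\subset\mathcal S\}$. Appending the letter $1$ to $a_n$, or to $b_n$, shows that $\mathcal G$ has elements on both sides of the unit circle. Hence $\mathcal G$ is a group.

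Inserting a word $w$ in the middle of the final run of $1$'s in $a_n$ divides $s$ by $c(w)=(k_{\mathbf 1}\circ f_w)'(\xi)/k_{\mathbf 1}'(\xi)$, where $\xi$ is the fixed point of $f_1$. As $c(w^{l+1})/c(w^l)\to\lambda_w$, Lemma \ref{mult} gives $\mathcal S=\mathcal G=\C^*$.

Appending fixed suffixes of general $\theta_1,\theta_2$ multiplies all these limits by one constant. A diagonal argument finishes the proof.
\end{proof}

\subsection{Subsystems with thin slices}
A set is \emph{$\tau$-thin} if there is $C$ with the following property. For all $0<r<\varrho$, every disc of radius $\varrho$ and every line $\ell$, the points of the set that lie in the disc and within $r$ of $\ell$ can be covered by $C(\varrho/r)^\tau$ discs of radius $r$.

The next proof averages over directions and then uses equidistribution of rotations along scales, a scheme familiar from \cite{HS}.

\begin{prop}\label{thin}
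For $\tau>\max(d-1,0)$ and $\e>0$, there is a subsystem whose attractor is $\tau$-thin and has dimension in $(d-\e,d)$.
\end{prop}

\begin{proof}
In this proof $\theta$ ranges over the compact space of finite and left-infinite words. Put $r_{\theta,a}=|(k_\theta\circ f_a)'(0)|$, so that $r_{\theta,ab}=r_{\theta,a}r_{\theta a,b}$. For a line $\ell$, let $\ell_a$ be its image under the affine map that takes $k_\theta\circ f_a$ to $k_{\theta a}$.

Say that $a$ is \emph{near} $(\theta,\ell)$ if $\dist(0,\ell_a)\le C_1$. Then $ab$ is near $(\theta,\ell)$ exactly when $b$ is near $(\theta a,\ell_a)$. For $C_1$ large, this implies that $a$ is near $(\theta,\ell)$, by \eqref{contr}.

Fix a continuous $\kappa$ with $1_{[0,C_1]}\le\kappa\le1_{[0,2C_1]}$. For $\xi\in K$ and $e\in S^1$, set
$$E(\theta,\ell)=\sum_{|a|=q}r_{\theta,a}^\tau\,\kappa(\dist(0,\ell_a)),\qquad
\bar E(\theta,\xi,e)=E\big(\theta,\,k_\theta(\xi)+\mathbb R\,k_\theta'(\xi)e\big).$$
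Choose $0<\alpha<\min(d,1)$ with $\tau+\alpha>d$. Then
$$\int\bar E\,de\ll\sum_{|a|=q}\frac{r_a^{\tau+\alpha}}{(r_a+|\xi-f_a(0)|)^\alpha}
\ll\max_{|a|=q}r_a^{\tau+\alpha-d}\int\frac{d\mu(\zeta)}{|\xi-\zeta|^\alpha}.$$
Fix $q$ so large that $\int\bar E\,de\le1/8$ for all $\theta,\xi$. Let $\mu'$ be the Bernoulli measure on $K$ with weights proportional to $r_a^d$, $a\in I^q$. For $q$ large we also have $\mu'(f_wK)\le r_w^{d-\e/2}$ for all words $w$ in the alphabet $I^q$.

Consider the skew product
$$\big(f_a\xi,\ e f_a'(\xi)/|f_a'(\xi)|\big)\mapsto(\xi,e)\qquad(a\in I^q).$$
It is ergodic for $\mu'\times de$. Otherwise a non-zero power of the rotation cocycle would be a measurable coboundary, hence a continuous one \cite[Ch.~4]{PP}. This contradicts Lemma \ref{mult} for the alphabet $I^q$.

Apply Birkhoff's theorem to $\bar E$ on the natural extension, where $\theta\mapsto\theta a$. The averages are equicontinuous in $e$, and their dependence on $\theta$ disappears in the limit. So for $\mu'$-a.e.\ $\xi$ they converge, uniformly in $(\theta,e)$, to a constant at most $1/8$.

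For large $n$ we can therefore find a proper subset $W\subset(I^q)^n$, of $\mu'$-mass at least $1/2$, such that each $f_w(K)$, $w\in W$, contains a point $\xi$ at which the $n$-th averages are at most $1/4$ for all $(\theta,e)$. Since $\sum_Wr_w^{d-\e/2}\ge1/2$, the subsystem $W$ has dimension in $(d-\e,d)$ for large $n$.

Let $w\in W$ be near $(\theta,\ell)$, and let $w_j$ be its prefix of length $qj$. The line $\ell_{w_j}$ passes within $O(2^{j-n})$ of $k_{\theta w_j}(f_{w_j}^{-1}\xi)$. By uniform continuity, the numbers $E(\theta w_j,\ell_{w_j})$, $0\le j<n$, have mean at most $1/2$ when $n$ is large. Their product is thus at most $1$. On the other hand, induction on $n$ gives
$$\sum_{w\in(I^q)^n\text{ near }(\theta,\ell)}r_{\theta,w}^\tau\prod_{j<n}E(\theta w_j,\ell_{w_j})^{-1}\le1 .$$
Hence $\sum r_{\theta,w}^\tau\le1$, where the sum is over the $w\in W$ near $(\theta,\ell)$. By iteration, the same bound holds for any family of words in the alphabet $W$, none of which is a prefix of another.

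Now cover the part of the new attractor in a disc of radius $\varrho\le1$ by $O(1)$ cylinders $a$ with $r_a\asymp\varrho$. Subdivide them into cylinders $ab$ with $r\le r_{ab}\ll r$. If $ab$ comes within $r$ of a line, then $b$ is near the corresponding rescaled line for $\theta=a$. So there are at most $(r_a/r)^\tau$ such $b$.
\end{proof}

\begin{lem}\label{cubic}
Let $K'$ be $\tau$-thin and $0<\tau<\tau'$. Then the same covering property holds with exponent $\tau'$ for the curves $\{\re P=0\}$ in place of lines, uniformly over non-constant complex polynomials $P$ of degree at most $3$.
\end{lem}

\begin{proof}
Fix a large integer $b$. Let $N_j$ count the grid squares of side $l=\varrho b^{-j}$ that meet $K'$ in the given disc and come within $l$ of the curve. All but $O(b^2)$ of them are at distance at least $Cbl$ from the zeros of $P'$. Near such a square, the curve stays within $l/b$ of a line, so $O(b^\tau)$ of its subsquares are counted. For $b$ large this gives $N_{j+1}\le b^{\tau'}N_j+O(b^4)$. Hence $N_j\ll b^{\tau'j}$.
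\end{proof}

\section{Systems of inverse branches of a rational map}
In this section $J=J(R)$ is neither the sphere nor contained in a circle. We need the following theorem of Levin; see also \cite[\S2.2]{DFG}, where it is likewise combined with linearizing maps.

\begin{thm}[\cite{Le}]\label{levin}
Let $U$ be a disc meeting $J$. Consider a normal family of holomorphic maps $\varphi:U\to\hat\C$ with $\varphi^{-1}(J)=J\cap U$. If it has no constant limit function, then it is finite.
\end{thm}

By a \emph{branch of order $p$} we mean a branch of $R^{-p}$ defined near $\overline\D$.

\begin{lem}\label{sep}
A system consisting of branches of a common order $p$ is Schwarzian separated.
\end{lem}

\begin{proof}
Put $F=R^p$. If $\theta=\vartheta a$, then $k_\vartheta\circ f_a=A\circ k_\theta$, where $A$ is affine and $|A'|\asymp r_a$. Thus
$$k_\theta^{-1}=F^{|a|}\circ k_\vartheta^{-1}\circ A .$$
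The right side is defined on a disc about $0$ of radius $\gg1/r_a$. So $k_\theta^{-1}$ extends to a meromorphic function $\Psi_\theta$ on $\C$. It factors through every iterate of $F$, so it is not rational.

Suppose that $T=k_{\tilde\theta}\circ k_\theta^{-1}$ has constant Schwarzian derivative. Then $T$ is a M\"obius function of $\zeta$ or of $e^{c\zeta}$, and $\Psi_\theta=\Psi_{\tilde\theta}\circ T$. A pole of $T$ would make $\Psi_{\tilde\theta}$ meromorphic at $\infty$. So either $T$ is entire and periodic, or it is affine, and then it is the identity by our normalization.

Suppose that $T$ has a period $w\ne0$. Then so does $\Psi_\theta$. The maps $\varphi_a=k_\vartheta^{-1}\circ(k_\vartheta+A'w)$ satisfy $F^{|a|}\circ\varphi_a=F^{|a|}$, so they preserve $J$. They differ from the identity, and tend to it on $D$ as $|a|\to\infty$. This contradicts Theorem \ref{levin}.

Suppose that $k_\theta=k_{\tilde\theta}$. Write $\theta=\vartheta a_n$ and $\tilde\theta=\tilde\vartheta b_n$ with $r_{a_n}\asymp r_{b_n}\to0$, and let $A,\tilde A$ be the corresponding affine maps. Then
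$$\varphi_n=f_{b_n}\circ f_{a_n}^{-1}=k_{\tilde\vartheta}^{-1}\circ\tilde A\circ A^{-1}\circ k_\vartheta$$
extends to a disc of fixed radius about $f_{a_n}(0)$. There $|\varphi_n'|\asymp1$ and $F^{|b_n|}\circ\varphi_n=F^{|a_n|}$. Pass to a subsequence along which $f_{a_n}(0)$ converges to a point of $K\subset J$. By Theorem \ref{levin}, we may assume that all $\varphi_n$ equal one map $\varphi$ on a fixed disc about that point.

Comparing the relations for $1$ and $n$ gives $|b_n|-|b_1|=|a_n|-|a_1|$. Moreover
$$F^{|a_1|}\circ f_{a_n}=F^{|b_1|}\circ\varphi\circ f_{a_n}=F^{|b_1|}\circ f_{b_n}.$$
So $\theta$ and $\tilde\theta$ have the same suffix of length $|a_n|-|a_1|$ for every $n$, and $\theta=\tilde\theta$.
\end{proof}

\begin{prop}\label{julia}
Let $\e>0$. After a M\"obius conjugation of $R$, there is a Schwarzian separated, non-flat system of branches of dimension greater than $\hd R-\e$. Moreover, every open set meeting $J$ contains the image of a branch.
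\end{prop}

\begin{proof}
The construction in \cite[\S3]{Re} gives a round disc, which we take to be $\D$, and a system of branches of dimension $d>\hd R-\e$. The words of length $n$ have $O(n)$ different orders, so those of some one order satisfy $\sum r_a^d\gg1/n$. We may therefore assume that all orders are equal.

If an open set $O$ meets $J$, then $R^l(O)\supset J$ for some $l$. Near a point of $K$ that is not a critical value of $R^l$, there is a local inverse of $R^l$ with values in $O$. Composing it with a suitable $f_a$ proves the last assertion.

Let $\xi_1$ be the fixed point of $f_1$. The map $k=k_{\mathbf 1}$ linearizes $f_1$. If a non-empty relatively open subset of a Julia set lies in a smooth curve, then the Julia set lies in a circle \cite{BE,EvS}. So $k(J\cap\D)$ does not lie in a line. We can thus choose branches $h_2,h_3$, with small images in $\D$ and fixed points $\xi_2,\xi_3$, such that $k(\xi_1),k(\xi_2),k(\xi_3)$ are not collinear.

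Let $p$ be a large common multiple of the orders. Form a new system from the iterates of $h_2$ and $h_3$ of order $p$, together with all $f_a$ of order $p$ whose closed images miss theirs. The omitted cylinders lie in shrinking neighborhoods of $\xi_2,\xi_3$, so their $\mu$-mass tends to $0$ as $p\to\infty$. For large $p$, the new system contains an iterate of $f_1$ and has dimension greater than $\hd R-\e$. It is Schwarzian separated by Lemma \ref{sep}.

Suppose that a non-zero harmonic function $U$ vanishes on the new attractor $K'$. The critical points of $U$ are isolated. So, after composing $U$ with a word of the new system, we may assume that $\nabla U(\xi_1)\ne0$. The set $k(K')$ is mapped into itself by an affine contraction fixing $k(\xi_1)$. Blowing up at this point shows that $k(K')$ lies in a line, a contradiction.
\end{proof}

\section{Configurations and resonances}\label{s:conf}
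From now on $\Phi_1,\Phi_2$ are Schwarzian separated systems satisfying \eqref{contr}, with dimensions $d_1>d_2$. We assume that $\Phi_1$ is non-flat, and that $K_2$ is $\tau$-thin, where
$$0<\tau<\sigma:=d_1+d_2-2 .$$

\subsection{The space of configurations}
Let $X$ be the space of tuples $z=(\theta_1,u_1,\theta_2,u_2,t)$ with $\theta_i\in\Sigma_i$, $u_i\in\C^*$ and $t\in\C$. We call $\theta_1,\theta_2$ the \emph{pasts} of $z$, and $s=u_2/u_1$ its \emph{slope}. We identify $z$ with the pair of \emph{charts}
$$g_1=u_1k_{\theta_1},\qquad g_2=t+u_2k_{\theta_2},$$
taken modulo a common translation. The dilate $2^nz$ has charts $2^ng_i$. Translation by $w\in\C$ replaces $t$ by $t+w$.

For words $a,b$, possibly empty, let $z(a,b)$ have charts $g_1\circ f_a$ and $g_2\circ f_b$. It is a \emph{descendant} of $z$, and $z$ is an \emph{ancestor} of it. The map $z\mapsto z(a,b)$ commutes with dilations and translations. It is a homeomorphism onto the set of points whose pasts end in $a$ and $b$.

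If $|u_i(z)|\le2^{n_i}$, let $A_{n_1,n_2}z$ be the highest ancestor of $z$ with $|u_i|\le2^{n_i}$ for $i=1,2$. By \eqref{contr}, every ancestor $y$ has this form, with $n_i=\lceil\log|u_i(y)|\rceil$. Put $A_n=A_{n,n}$, and say that $z$ has \emph{level} $n$ if $A_nz=z$. Then $|u_i|\asymp2^n$, and passing to any descendant changes $t$ by at most $C2^n$. Fix $L\ge2C+2$, and set
$$B_n=\{z\text{ of level }n:\ |t|\le L2^n\}=2^nB_0 .$$
Then $A_n(B_j)\subset B_n$ for $j\le n$.

We also need ancestors that are defined by words alone. For $z\in B_0$ and $j\ge0$, let $\Theta_j(z)=(a,b)$ consist of the shortest suffixes of its pasts with $r_a,r_b\le2^{-j}$. Define $\hat A_jz$ by $z=(\hat A_jz)(a,b)$. Then $|u_i(\hat A_jz)|\asymp2^j$, so the slope of $\hat A_jz$ lies in a fixed compact annulus $\mathcal A\subset\C^*$.

\subsection{Resonances are rare}
Let $y\in X$ have pasts $\theta_i$ and charts $g_i$. For another pair of pasts $\tilde\theta=(\tilde\theta_1,\tilde\theta_2)$ and for $\xi\in D^2$, put
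$$q(y,\tilde\theta,\xi)=\frac{(S_{\tilde\theta_1}-S_{\theta_1})(\xi_1)}{g_1'(\xi_1)^2}-\frac{(S_{\tilde\theta_2}-S_{\theta_2})(\xi_2)}{g_2'(\xi_2)^2}.$$
By \eqref{schw},
\begin{equation}\label{qinv}
q\big(y(a,b),(\tilde\theta_1a,\tilde\theta_2b),\xi\big)=q\big(y,\tilde\theta,(f_a\xi_1,f_b\xi_2)\big).
\end{equation}
Call $\tilde\theta$ a \emph{rival} of $y$ if $\tilde\theta_i$ and $\theta_i$ have different last letters for at least one $i$. Call $(y,\xi)$ \emph{resonant} if $q(y,\tilde\theta,\xi)=0$ for some rival. This is a closed condition on $(\theta_1,\theta_2,s,\xi)$.

\begin{lem}\label{null}
For every $y$, the set of $\xi$ with $(y,\xi)$ resonant is $\mu_1\times\mu_2$-null.
\end{lem}

\begin{proof}
Consider a bounded family of holomorphic functions on a neighborhood of $D$ which, for every small $r$, is covered by $O(r^{-\alpha})$ balls of radius $r$ in the supremum norm. We claim that the zeros in $D$ of its non-zero members form a set of dimension at most $\alpha$. Indeed, each such zero satisfies $F^{(j)}=0$ and $|F^{(j+1)}|>1/l$ for some integers $j,l$. For fixed $j,l$, the zeros of this kind that come from one ball lie in $O(1)$ discs of radius $O(r)$.

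By \eqref{schw}, the family $\{S_{\tilde\theta_i}\}$ has this covering property with $\alpha=d_i/2$. For fixed $\xi_2$, the functions $\xi_1\mapsto q(y,\tilde\theta,\xi)$ with $\tilde\theta_1\ne\theta_1$ are non-constant. Their zeros therefore form a set of dimension at most $(d_1+d_2)/2<d_1$, which is $\mu_1$-null. If $\tilde\theta_1=\theta_1$, then $q=0$ confines $\xi_2$ to a set of dimension at most $d_2/2$, which is $\mu_2$-null.
\end{proof}

\subsection{Weights}
Fix $\tau'\in(\tau,\sigma)$, and put
$$\gamma=(\sigma-\tau')/3,\qquad p=\sigma/3000,\qquad\e=p\gamma/3 .$$
Let $\Lambda$ be a large constant depending only on the two systems. It is specified in Lemma \ref{decode}.

Let $M$ be a large integer, and let $a,b$ be words of length $M$. Let $\mathcal R(y,a,b)$ be the set of slopes in $\mathcal A$ of resonant pairs $(y',\xi)$ such that $\xi\in f_aD\times f_bD$ and the pasts of $y'$ have the same last $M$ letters as those of $y$. Define
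$$\psi(y,a,b)=\Lambda\min\big\{1,\ (2-M\dist(s(y),\mathcal R(y,a,b)))_+\big\},$$
with $\psi=0$ if $\mathcal R$ is empty. This function depends on finitely many letters and, in a Lipschitz way, on $s(y)$. It vanishes unless $s(y)$ lies in a fixed compact annulus. By compactness, there is $c>0$ such that
\begin{equation}\label{gap}
s(y)\in\mathcal A,\quad\psi(y,a,b)<\Lambda\quad\Longrightarrow\quad|q(y,\tilde\theta,\xi)|\ge c\,|u_1(y)|^{-2}
\end{equation}
for all rivals $\tilde\theta$ and all $\xi\in f_aD\times f_bD$. Moreover,
\begin{equation}\label{mean}
\sup_y\sum_{|a|=|b|=M}\psi(y,a,b)\,\mu_1(f_aK_1)\,\mu_2(f_bK_2)\to0\quad\text{as }M\to\infty .
\end{equation}
To see this, let the pasts and slopes of points $y_M$ converge to those of $y$. If $\xi$ lies in a product cylinder with $\psi(y_M,a,b)>0$ for infinitely many $M$, then $(y,\xi)$ is resonant. Now apply Lemma \ref{null} and Fatou's lemma.

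Define a continuous function $v$ on $X$ by $v(y(a,b))=\psi(y,a,b)$ for $|a|=|b|=M$. For a descendant $z$ of $y$, let $V(y,z)$ be the sum of $v$ over the ancestors of $z$ that are not ancestors of $y$. Only ancestors with slope in a compact annulus contribute, so the sum is finite. The function $V$ is non-negative, additive along chains of descendants, and invariant under dilations and translations.

\begin{lem}\label{total}
If $M$ is large, then for all $y$ of level $n$ and all $j\le n$,
$$2^{(\sigma+2-\e)(n-j)}\ll\sum_z2^{-V(y,z)}\ll2^{(\sigma+2)(n-j)},$$
where $z$ runs over the descendants of $y$ of level $j$.
\end{lem}

\begin{proof}
Choose a point with law $\mu_1\times\mu_2$, and let $z=y(a,b)$ be the descendant of level $j$ whose cylinders contain it. Each $z$ has probability $\asymp2^{-(\sigma+2)(n-j)}$. This gives the upper bound.

Apart from $O_M(1)$ terms, $V(y,z)$ is at most the sum of $\psi(y(a',b'),\cdot,\cdot)$ over the prefixes $a',b'$ of $a,b$, evaluated on the next $M$ letters of the random point. Only $O(n-j+1)$ pairs of prefixes have slope in the relevant annulus. Given $a',b'$, the remaining letters have law $\ll\mu_1\times\mu_2$. By \eqref{mean}, the mean of $V(y,z)$ is at most $\e(n-j)+O_M(1)$ for large $M$. Jensen's inequality gives the lower bound.
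\end{proof}

We fix such an $M$.

\section{Conformal measures from empty intersections}\label{s:meas}
\subsection{Construction}
For $y\in X$, define the locally finite measure
$$\omega_y=\sum_{a,b}2^{-V(y,y(a,b))}\delta_{y(a,b)} .$$
For $y\in B_n$, put $Z_m(y)=\omega_y(B_{n-m})$. The sequence $\sup_{B_0}Z_m$ is submultiplicative, so we may set
$$\beta_*=\lim_m\tfrac1m\log\sup_{B_0}Z_m=\inf_m\tfrac1m\log\sup_{B_0}Z_m .$$
As $t(y)$ varies over $|t|\le L$, each descendant of $y\in B_0$ of level $-m$ lies in $B_{-m}$ for a proportion $4^{-m}$ of the values. So Lemma \ref{total} gives
\begin{equation}\label{bstar}
\beta_*\ge\sigma-\e .
\end{equation}

\begin{definition}
A Radon measure $\nu$ on $X$ is \emph{conformal} if, for all $a,b$, the map $y\mapsto y(a,b)$ sends $2^{-V(y,y(a,b))}d\nu(y)$ to the restriction of $\nu$ to its image.
\end{definition}

For conformal $\nu$, and $F\ge0$ supported in $\{|u_1|\le2^{n_1},\,|u_2|\le2^{n_2}\}$, we have
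\begin{equation}\label{disint}
\nu(F)=\int_{\{y\,:\,A_{n_1,n_2}y=y\}}\omega_y(F)\,d\nu(y).
\end{equation}
Fix $\chi\in C_c(X)$ with $0\le\chi\le1$, equal to $1$ on $\{c_0\le|u_i|\le2,\ |t|\le2L\}$. Here $c_0>0$ is less than half of the infimum of $|u_1|$ and $|u_2|$ on $B_0$.

\begin{prop}\label{exist}
Let $g_1,g_2$ be univalent. Suppose that $g_1(K_1)$ and $t+g_2(K_2)$ intersect stably for no $t$. Then for every $\beta<\beta_*$ there is a conformal measure $\nu$ with
\begin{equation}\label{hom}
\nu(B_0)=1,\qquad\nu(2E)=2^{-\beta}\nu(E)\quad\text{for all Borel }E\subset X .
\end{equation}
\end{prop}

\begin{proof}
For each $m$, choose $y_m\in B_0$ with $Z_m(y_m)\ge2^{\beta_*m}/2$. By Lemma \ref{slopes}, there are words $a_m,b_m$ of length at least $m$, and numbers $\lambda\in\C^*$ and $t\in\C$, such that the charts $\lambda g_1\circ f_{a_m}$ and $\lambda(t+g_2\circ f_{b_m})$ approximate $y_m$ as closely as we wish. The words end in long suffixes of the pasts of $y_m$.

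By hypothesis, an arbitrarily small perturbation makes the two sets disjoint. Denote the perturbed systems by $f^m$, and the perturbations of $\lambda g_1$ and $\lambda(t+g_2)$ by $g_1^m$ and $g_2^m$. We take $f^m\to f$. Fix pasts $\theta_1^0,\theta_2^0$, and put
$$z_{a,b}=\big(\theta_1^0a,\ (g_1^m f_a^m)'(0),\ \theta_2^0b,\ (g_2^m f_b^m)'(0),\ g_2^mf_b^m(0)-g_1^mf_a^m(0)\big).$$
Let $W_{a,b}$ be proportional to $2^{-\sum v(z_{a',b'})}$, the sum being over all prefixes $a',b'$ of $a,b$, and normalize so that $W_{a_m,b_m}=1$. Define
$$\nu_m=\sum_{n\ge0}2^{-\beta n}\sum_{a,b}W_{a,b}\,\delta_{2^nz_{a,b}},$$
where $a,b$ run over the extensions of $a_m,b_m$.

Since the perturbed sets are disjoint, $|t(z_{a,b})|$ is bounded below for long $a,b$. Hence $\nu_m$ is locally finite. If the approximations are close enough, the terms with $n=m$ give
$$\nu_m(\chi)\ge2^{(\beta_*-\beta)m}/4\to\infty .$$

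Let $Y\subset X$ be compact, and let $n_0$ be large in terms of $Y$. The atoms in $Y$ with $n<n_0$ have total mass $O_Y(1)$. For an atom in $Y$ with $n\ge n_0$, take the shortest prefixes $a',b'$ that extend $a_m,b_m$ and satisfy $2^{n-n_0}|u_i|\le2$. This deletes $O_Y(1)$ letters. We have $\chi(2^{n-n_0}z_{a',b'})=1$ and $W_{a',b'}\ge W_{a,b}$. Therefore $\nu_m(Y)\ll_Y\nu_m(\chi)+1$, and a subsequence of $\nu_m/\nu_m(\chi)$ converges weakly to a Radon measure $\nu\ne0$.

Homogeneity follows by shifting $n$, since the terms with $n=0$ disappear in the limit.

For conformality, note that $[g_1^m\circ f_a^m]-k_{\theta_1^0a}\to0$ as $m$ and $|a|$ tend to infinity. Indeed, both maps are close to $k_{a'}$ for a suffix $a'$ of large fixed length. The same holds for the second system. So, uniformly for $y=2^nz_{a,b}$ in a compact set, $2^nz_{ai,b}$ is within $o(1)$ of $y(i,\emptyset)$, and
$$W_{ai,b}/W_{a,b}=2^{-V(y,y(i,\emptyset))}+o(1).$$
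The atoms with $a=a_m$ have bounded mass on compact sets, and disappear in the limit. This proves conformality for a letter of the first system, and the second is treated in the same way.

Finally, every point has an ancestor in some $B_n$. So $\nu(B_0)>0$, and we normalize.
\end{proof}

\subsection{Generic points}
By \eqref{bstar}, we can fix
\begin{equation}\label{beta}
\beta\in(\beta_*-2\e,\beta_*)\smallsetminus[\sigma-\e,\sigma],\qquad\text{and then }\beta\ge\sigma/2 .
\end{equation}
From now on we suppose that $\nu$ is a conformal measure satisfying \eqref{hom} for this $\beta$. We will reach a contradiction.

\begin{lem}\label{generic}
For $\nu$-a.e.\ $z$ with $\chi(z)>0$, there is a conformal measure $\nu_z$ with the following properties.
\begin{enumerate}
\item For each $l\in\mathbb Z$, we have $\omega_y/\omega_y(\chi)\to\nu_z$ weakly along $y=A_{n,n+l}z$, as $n\to\infty$.
\item $\nu_z(B_n)\ll_z(1+n^2)2^{-\beta n}$ for all $n\in\mathbb Z$.
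\end{enumerate}
\end{lem}

\begin{proof}
Let $F\in C_c(X)$, and let $Y$ be a compact set containing the supports of $F$ and $\chi$. For large $n$, the maps $A_{n,n+l}$ generate decreasing $\sigma$-algebras on $Y$, whose intersection does not depend on $l$. By \eqref{disint}, the conditional expectation of $F$ for $\nu|_Y$ is $\omega_y(F)/\omega_y(Y)$.

These converge a.e.\ by the reverse martingale theorem, and the limit for $F=\chi$ is positive a.e.\ on $\{\chi>0\}$. Taking ratios, for a countable dense family of $F$, proves (1). On a given compact set, $\omega_y$ satisfies the conformality relation for given $a,b$ once both $|u_i(y)|$ are large. So $\nu_z$ is conformal.

For $F\ge0$, \eqref{disint} and Fatou's lemma give $\int\chi(z)\nu_z(F)\,d\nu(z)\le\nu(F)$. Take $F=\chi(2^{-n}\,\cdot)$. By \eqref{hom}, the series $\sum_n(1+n^2)^{-1}2^{\beta n}\nu_z(B_n)$ is then integrable against $\chi\,d\nu$. This gives (2).
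\end{proof}

We call such $z$ \emph{generic}. Generic points with a common ancestor have the same $\nu_z$. Let $\Stab(z)\subset\C$ be the group of translations that preserve $\nu_z$ up to a positive factor.

\begin{lem}\label{proper}
For generic $z$, we have $\Stab(z)\ne\C$.
\end{lem}

\begin{proof}
Suppose that $\Stab(z)=\C$. The factors form a continuous homomorphism $\C\to\mathbb R_{>0}$. The points of level $0$ with $|t|\le2^n$ have $\nu_z$-measure $\ll2^{4n}\nu_z(B_n)$. This measure is positive for large $n$, and grows at most polynomially in $2^n$. So the homomorphism is trivial.

Thus $\nu_z$ is the product of Lebesgue measure in $t$ and a measure on the other coordinates. By conformality and Lemma \ref{total},
$$2^{(\sigma-\e)(n-j)}\ll\nu_z(B_j)/\nu_z(B_n)\ll2^{\sigma(n-j)}\qquad(j\le n).$$
Compare with Lemma \ref{generic}(2). Taking $n=0$ and $j\to-\infty$ gives $\beta\ge\sigma-\e$. Taking $j=0$ and $n\to\infty$ gives $\beta\le\sigma$. This contradicts \eqref{beta}.
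\end{proof}

\section{Window estimate and the choice of nearby points}
We write $\Pp$ for the probability measure $\nu|_{B_0}$, with expectation $\E$ and Shannon entropy $H$. We fix a large integer $m$, depending only on the systems and on $V$. In particular, we require $\sup Z_m\le2^{(\beta_*+\e)m}$ and $14/m\le\sigma/300$.

\subsection{Windows}
Let $n\ge0$. By \eqref{disint}, $A_nz$ has law $Z_n\,d\nu$ on $B_n$. Given $A_nz=y$, the point $z$ has probability $2^{-V(y,z)}/Z_n(y)$. Since $\E[1/Z_n(A_nz)]\le\nu(B_n)=2^{-\beta n}$, Jensen's inequality gives
\begin{equation}\label{ent}
H(z\mid A_nz)-\E V(A_nz,z)=\E\log Z_n(A_nz)\ge\beta n .
\end{equation}

For $n\ge m$, let $\pi_y$ be the conditional law of $A_{n-m}z$ given $A_nz=y$. Call $y$ \emph{spread} if $H(\pi_y)\ge(\sigma-\gamma)m$.

\begin{prop}[Window estimate]\label{window}
For every $k\ge1$,
$$\sum_{j=1}^k\Pp(A_{jm}z\text{ is not spread})\le pk .$$
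\end{prop}

\begin{proof}
By concavity of the logarithm, $H(\pi_y)-\int V(y,\cdot)\,d\pi_y\le\log Z_m(y)$. So
$$\Delta(y):=(\beta_*+\e)m-H(\pi_y)+\int V(y,\cdot)\,d\pi_y\ge0 .$$
The chain rule, \eqref{ent} and \eqref{beta} give $\sum_{j=1}^k\E\Delta(A_{jm}z)\le3\e km=p\gamma km$. If $y$ is not spread, then $\Delta(y)\ge\gamma m$ by \eqref{bstar}. Apply Markov's inequality.
\end{proof}

\subsection{Jets of the transition map}
Fix $\eta>0$ and a finite Borel partition $\cQ$ of $B_0$. Let $N$ be large. For $z\in B_0$, let $g_1,g_2$ be the charts of $\hat A_Nz$. Write $\Theta_N(z)=(a,b)$, and put $\xi_1=f_a(0)$ and $\xi_2=f_b(0)$.

We have $|g_i'|\asymp2^N$ near $D$, and $|g_1(\xi_1)-g_2(\xi_2)|\le L$. So the \emph{transition map} $h=g_2^{-1}\circ g_1$ is defined and bounded on a disc of fixed radius about $\xi_1$. It satisfies
\begin{equation}\label{h}
h(\xi_1)=\xi_2+O(2^{-N}),\qquad h'(\xi_1)=\frac{g_1'(\xi_1)}{g_2'(\xi_2)}+O(2^{-N}),\qquad|h'(\xi_1)|\asymp1 .
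\end{equation}
For $n\ge0$, define
$$e_0^n(z)=2^N(h(\xi_1)-\xi_2),\qquad e_l^n(z)=2^{N+l(n-N)}\frac{h^{(l)}(\xi_1)}{l!}\quad(l=1,2,3).$$
Let $\cP_n$ be the partition generated by $\cQ$, by $\Theta_N$, and by the cell containing $(e_0^n,\dots,e_3^n)$ in the grid of side $\eta$ in $\C^4$. These partitions increase with $n$. Each atom of $\cP_n$ contains at most $2^{12m}$ atoms of $\cP_{n+m}$. Since the $e_l^0$ are bounded, $H(\cP_0\mid\Theta_N)$ is bounded independently of $N$.

Put $k=\lfloor0.74N/m\rfloor$ and $N'=\lfloor1.1N\rfloor$. The next lemma says that the jet almost determines the pasts beyond height $N$.

\begin{lem}\label{decode}
If $\Lambda$ is large in terms of the two systems, then for all large $N$,
$$H(\Theta_{N'}\mid\cP_{km})\le\sigma N/200 .$$
\end{lem}

\begin{proof}
Let $z,\tilde z$ lie in one atom of $\cP_{km}$. The first three derivatives of their transition maps at $\xi_1$ differ by $O(2^{2N-3km})=O(2^{-0.22N})$. The same is then true of their Schwarzian derivatives. If $\theta_i$ are the pasts of $\hat A_Nz$, the Schwarzian derivative of $h$ is $S_{\theta_1}-(S_{\theta_2}\circ h)(h')^2$. Subtract the two formulas, divide by $g_1'(\xi_1)^2$, and use \eqref{h}. This gives
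\begin{equation}\label{qsmall}
q(\hat A_Nz,\tilde\theta,\xi)=O(2^{-2.22N}),
\end{equation}
where $\tilde\theta$ is the pair of pasts of $\hat A_N\tilde z$.

Let $N\le j<N'$. Call $j$ \emph{penalized} for $z$ if $\psi(\hat A_jz,a,b)=\Lambda$, where $a,b$ are the first $M$ letters of the two words of $\Theta_j(z)$. Suppose that $j$ is not penalized for $z$, and that $\Theta_j(\tilde z)=\Theta_j(z)$. If the pasts of $\hat A_j\tilde z$ formed a rival of $\hat A_jz$, then \eqref{qinv} and \eqref{gap} would give
$$|q(\hat A_Nz,\tilde\theta,\xi)|\gg2^{-2j}\ge2^{-2.2N},$$
contrary to \eqref{qsmall}. So these pasts have the same last letters as those of $\hat A_jz$. By \eqref{contr}, it follows that $\Theta_{j+1}(\tilde z)=\Theta_{j+1}(z)$. Therefore
$$H(\Theta_{j+1}\mid\cP_{km}\vee\Theta_j)\le\log(|I_1||I_2|)\ \Pp(j\text{ is penalized}).$$

Each penalized $j$ gives a term $\Lambda$ in $V(A_{2N}z,z)$, and each term arises from boundedly many $j$. By \eqref{ent},
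$$\E V(A_{2N}z,z)\le H(z\mid A_{2N}z)\le8N+O(1).$$
Summing over $j$ gives $H(\Theta_{N'}\mid\cP_{km})\le C_2N/\Lambda$, where $C_2$ depends only on the systems. We take $\Lambda=200C_2/\sigma$.
\end{proof}

\subsection{Pairs that diverge at a window}
\begin{prop}\label{pairs}
For infinitely many $N$, there is $n\in[pN/2,\,0.74N]$ with the following property. Let $z,\tilde z$ be chosen independently in a random atom of $\cP_n$, so that each has law $\Pp$. Then, with probability at least $p$, the point $A_nz$ is spread and
\begin{equation}\label{apart}
\max_{1\le l\le3}|e_l^n(z)-e_l^n(\tilde z)|\ge\eta\,2^{-3m}.
\end{equation}
\end{prop}

\begin{proof}
The words leading from $A_Nz$ to $z$ differ from $\Theta_N(z)$ by $O(1)$ letters. So \eqref{ent} gives $H(\Theta_N)\ge\sigma N/2-O(1)$. It follows that
$$H(\Theta_{N'}\mid\Theta_N)\ge\sigma N/31$$
for infinitely many $N$. Otherwise, iterating $N\mapsto N'$ would give $H(\Theta_N)\le\sigma N/3+O(1)$ along a sequence. For large such $N$, Lemma \ref{decode} gives $H(\cP_{km}\mid\Theta_N)\ge\sigma N/40$. Hence
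$$\sum_{j=0}^{k-1}H(\cP_{(j+1)m}\mid\cP_{jm})\ge\sigma N/50 .$$

Choose $z,\tilde z$ as in the statement, with $n=jm$. Let $p_j$ be the probability that the grid cells of $e^{n+m}(z)$ and $e^{n+m}(\tilde z)$ have disjoint closures. Since $e_0^n$ does not depend on $n$, this event implies \eqref{apart}.

A cell touches $3^8$ cells, counting itself. Conditioning on $\tilde z$ and on the event above, we get
$$H(\cP_{n+m}\mid\cP_n)\le1+8\log3+12mp_j\le14+12mp_j .$$
As $k\le N/m$, it follows that $\sum_{j<k}p_j\ge\sigma k/720\ge4pk$. Discard the indices $j<pk$, and apply Proposition \ref{window}. Some remaining $j$ satisfies $p_j-\Pp(A_{jm}z\text{ is not spread})\ge p$.
\end{proof}

\section{Additional invariance and stable intersections}
\subsection{Reduction}
The rest of the proof rests on the following statement.

\begin{thm}\label{inv}
If $\nu$ is conformal and satisfies \eqref{hom} and \eqref{beta}, then some generic point $z$ has $\Stab(z)=\C$.
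\end{thm}

\begin{proof}[Proof of Theorem \ref{ifs}]
We may assume $d_1\ge d_2$, so that $d_1>1$. Choose $\tau$ with
$$\max(d_2-1,0)<\tau<d_1+d_2-2 .$$
By Proposition \ref{thin}, we can replace $\Phi_2$ by a subsystem so that the assumptions of Section \ref{s:conf} hold. If no translation were stable, Proposition \ref{exist} would give a measure $\nu$ for which Theorem \ref{inv} contradicts Lemma \ref{proper}. So a stable translation exists.

Now apply this to $g_1\circ f_a$ and $g_2\circ f_b$, for arbitrary words $a,b$ of the original systems. We get a stable translation in each set $g_1(f_aK_1)-g_2(f_bK_2)$, which proves density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{julia} gives systems for $R_1$ and $R_2$ with dimension sum above $2$. Let $O_i\subset\C$ be an open set meeting $J(R_i)$. Undoing the conjugations, we obtain charts $g_i:\D\to O_i$, each a M\"obius map followed by an inverse branch of an iterate of $R_i$. Theorem \ref{ifs} gives a stable intersection at some $t\in O_1-O_2$.

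All the branches involved are defined near $\overline\D$, so they vary continuously with $R_i$. The perturbed attractors are closures of sets of repelling periodic points. Their images under the perturbed charts thus lie in the perturbed Julia sets. So $t$ is a stable translation for $(R_1,R_2)$.
\end{proof}

\subsection{Choice of points}
We turn to the proof of Theorem \ref{inv}. Put $T=4\nu(\chi)/p$ and $\delta=\gamma/(50T)$. By the theorems of Lusin and Egorov, there is a compact set $G$ of generic points with these properties:
\begin{itemize}
\item the map $z\mapsto\nu_z$ is continuous on $G$;
\item for each $l$, the convergence in Lemma \ref{generic}(1) is uniform on $G$;
\item $\nu(\chi1_{G^c})\le p\delta/100$.
\end{itemize}
It suffices to prove the following.

\begin{prop}\label{two}
For every small $\eta>0$, there is $z_\eta\in G$ such that $\Stab(z_\eta)$ contains two $\mathbb R$-independent vectors of length $O(\eta)$.
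\end{prop}

Indeed, $\Stab(z_\eta)$ is then $O(\eta)$-dense in $\C$. The set of $(z,w)\in G\times\C$ with $w\in\Stab(z)$ is closed, because $\nu_z$ is non-zero and continuous on $G$. So any limit point $z$ of the $z_\eta$, as $\eta\to0$, has $\Stab(z)=\C$.

Fix a small $\eta$. For bounded, compactly supported $F\ge0$ and large $n_1,n_2$, \eqref{disint} gives
$$\E\,\frac{\omega_x(F)}{\omega_x(B_0)}\le\nu(F),\qquad x=A_{n_1,n_2}z .$$
Combine this with Markov's inequality and Proposition \ref{pairs}. For every $\cQ$, we obtain arbitrarily large $N$, an integer $n\in[pN/2,\,0.74N]$, and points $z,\tilde z\in G$ in one atom of $\cP_n$ with the following properties. The inequality \eqref{apart} holds, the point $y=A_nz$ is spread, and
\begin{equation}\label{markov}
\omega_y(\chi)\le T\omega_y(B_0),\qquad\omega_x(\chi1_{G^c})\le\delta\,\omega_x(B_0).
\end{equation}
Here $x$ is $y$, or any of the nine points $A_{n_1,n_2}\tilde z$ with $|n_i-n|\le1$. Such a choice is possible because the added conditions fail with total probability less than $p$.

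Take a sequence of such choices, with $N\to\infty$ and with the diameter of $\cQ$ tending to $0$. All limits below are along this sequence, and we pass to subsequences freely. We may assume that $z$ and $\tilde z$ converge to the same point $z_\eta\in G$.

\subsection{Polynomial divergence}
Every descendant $x=(\hat A_Nz)(a,b)$ has a \emph{partner} $\tilde x=(\hat A_N\tilde z)(a,b)$. The partner of $z$ is $\tilde z$. Put
$$\xi_1(x)=f_a(0),\qquad\xi_2(x)=f_b(0),\qquad\zeta(x)=2^{N-n}(\xi_1(x)-\xi_1),$$
and define
$$P(\zeta)=2^{-N}g_2'(\xi_2)\sum_{l=0}^3\big(e_l^n(z)-e_l^n(\tilde z)\big)\zeta^l .$$
The coefficients of $P$ are $O(\eta)$, so we may assume that $P\to P_\infty$. By \eqref{apart}, $P_\infty$ is not constant.

\begin{lem}\label{drift}
Uniformly over the descendants $x$ of $y$ with $|u_1(x)|,|u_2(x)|\ge2^{-N}$, the following hold.
\begin{enumerate}
\item The pasts of $x$ and $\tilde x$ have common suffixes of length tending to infinity, and $u_i(\tilde x)/u_i(x)\to1$.
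\item $t(\tilde x)=t(x)+P(\zeta(x))+o(1+|t(x)|)$.
\item $V(\tilde y,\tilde x)-V(y,x)\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\xi_i(x)=\xi_i+O(2^{n-N})$, so $\zeta(x)=O(1)$. Let $\tilde g_i$ and $\tilde h$ be the charts and transition map attached to $\tilde z$. Then
$$\frac{u_i(\tilde x)}{u_i(x)}=\frac{\tilde g_i'(\xi_i(x))}{g_i'(\xi_i(x))}=\frac{u_i(\tilde z)}{u_i(z)}\big(1+O(2^{n-N})\big)\to1 .$$
Since $N-n\to\infty$, this proves (1).

Next,
$$t(x)=g_2(\xi_2(x))-g_2(h(\xi_1(x)))=(1+o(1))\,g_2'(\xi_2)\big(\xi_2(x)-h(\xi_1(x))\big).$$
By (1), the last expression, with $\tilde h$ in place of $h$, equals $t(\tilde x)$. Taylor's theorem gives
$$g_2'(\xi_2)\,(h-\tilde h)(\xi_1(x))=P(\zeta(x))+O(2^{4n-3N}).$$
As $4n-3N\le-0.04N$, this proves (2).

By \eqref{h} and the bound on $e_1^n(z)-e_1^n(\tilde z)$,
$$\frac{s(\tilde x)}{s(x)}=\frac{h'(\xi_1)}{\tilde h'(\xi_1)}\big(1+O(2^{n-N})\big)=1+O(2^{-n}+2^{n-N}).$$
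The same estimate holds for all ancestors of $x$ with $|u_1|,|u_2|\ll2^n$. The sums $V(y,x)$ and $V(\tilde y,\tilde x)$ consist of $O(N)$ values of $\psi$, taken at such ancestors and at their partners, with identical letters. Since $\psi$ is Lipschitz in the slope and $pN/2\le n\le0.74N$, this proves (3).
\end{proof}

Since $\eta$ is small, the lemma has two consequences for large $N$. First, $\tilde y$ is one of the nine points in \eqref{markov}. Second, if $x$ descends from $y$ and one of $x,\tilde x$ lies in $B_0$, then $\chi=1$ at the other, and their weights in $\omega_y$ and $\omega_{\tilde y}$ differ by a factor of at most $2$. In particular,
$$\omega_{\tilde y}(B_0)\le2\omega_y(\chi)\le2T\omega_y(B_0).$$

Let $\pi$ be the conditional law of $A_{\lfloor n/2\rfloor}$ given $A_n=y$. Call a point $x$ in its support \emph{good} if both $x$ and $\tilde x$ have a descendant in $G$. By \eqref{markov}, the points that are not good have $\pi$-measure at most
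\begin{equation}\label{good}
\frac{\omega_y(\chi1_{G^c})+2\omega_{\tilde y}(\chi1_{G^c})}{\omega_y(B_0)}\le\delta+4\delta T\le\frac\gamma{10}.
\end{equation}

\begin{lem}\label{stab}
If $x$ is good and $\zeta(x)\to\zeta_\infty$, then $P_\infty(\zeta_\infty)\in\Stab(z_\eta)$.
\end{lem}

\begin{proof}
A descendant of $x$ in $G$ shares the ancestor $y$ with $z$, so its measure is $\nu_z$. The slope of $x$ stays in a compact annulus, and $|u_i(x)|\to\infty$. By the choice of $G$, we get $\omega_x/\omega_x(\chi)\to\nu_{z_\eta}$. In the same way, $\omega_{\tilde x}/\omega_{\tilde x}(\chi)\to\nu_{z_\eta}$.

All descendants $x'$ of $x$ satisfy $\zeta(x')=\zeta(x)+O(2^{-n/2})$. By Lemma \ref{drift} and the additivity of $V$, the measures $\omega_{\tilde x}/\omega_x(\chi)$ therefore converge to the translate of $\nu_{z_\eta}$ by $P_\infty(\zeta_\infty)$. Two normalizations of $\omega_{\tilde x}$ thus have non-zero limits, and these limits must be proportional.
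\end{proof}

\subsection{Proof of Proposition \ref{two}}
Let $Y$ be the set of points $A_{n-m}x$ with $x$ good. By \eqref{good}, $\pi_y(Y)\ge1-\gamma/10$. The support of $\pi_y$ has $O(2^{4m})$ points. Since $y$ is spread,
$$(\sigma-\gamma)m\le H(\pi_y)\le1+\log|Y|+\tfrac\gamma{10}(4m+O(1)).$$
As $m$ is large, this gives
\begin{equation}\label{many}
|Y|\ge2^{(\sigma-2\gamma)m}=2^{(\tau'+\gamma)m}.
\end{equation}

Choose one good $x$ below each point of $Y$. We may assume that $|Y|$ is constant along our sequence, and that each of the numbers $\zeta(x)$ converges. By Lemma \ref{stab}, the values of $P_\infty$ at the limits lie in $\Stab(z_\eta)$. They have modulus $O(\eta)$. Suppose that they all lie on a real line through $0$, say $\{w:\re(cw)=0\}$.

Each chosen $x$ lies in $B_{\lfloor n/2\rfloor}$, so $\xi_2(x)=h(\xi_1(x))+O(2^{n/2-N})$. By \eqref{h},
$$2^{N-n}(\xi_2(x)-\xi_2)=h'(\xi_1)\,\zeta(x)+o(1).$$
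So the points $\xi_2(x)$ lie in a disc of radius $O(2^{n-N})$. They are within $o(2^{n-N})$ of $K_2$, and within $o(2^{n-N})$ of the curve
$$\big\{\xi:\ \re\big(c\,P_\infty(2^{N-n}(\xi-\xi_2)/h'(\xi_1))\big)=0\big\}.$$
By Lemma \ref{cubic}, they can be covered by $O(2^{\tau'm})$ discs of radius $2^{n-m-N}$.

Each of these discs contains $\xi_2(x)$ for only $O(1)$ of the chosen $x$. Indeed, a point of $Y$ has the form $(\hat A_Nz)(a,b)$ with $r_a\asymp r_b\asymp2^{n-m-N}$. The disc determines $b$ up to $O(1)$ choices. The condition $|t|\le L2^{n-m}$ then determines $a$ up to $O(1)$ choices.

Hence $|Y|\ll2^{\tau'm}$, with a constant independent of $m$. As $m$ is large, this contradicts \eqref{many}. So two of the values are $\mathbb R$-independent. This proves Proposition \ref{two}, and with it Theorem \ref{inv}.\qed

\end{document}
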